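# Non-commutative crepant resolutions of toric singularities exist after dilation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Van den Bergh conjectured that the Gorenstein toric ring of every lattice polytope $P$ has a non-commutative crepant resolution. We prove this for every polytope, in every dimension, after replacing $P$ by a sufficiently divisible dilate. For alcoved polytopes we prove it without dilation. We deduce that every normal affine toric ring is the centre of a homologically homogeneous order.

## 1. Introduction

We work over an algebraically closed field $\Bbbk$ of characteristic zero. A *non-commutative crepant resolution* (NCCR) of a Gorenstein normal domain $R$ is an algebra $\operatorname{End}_R(N)$, with $N\ne0$ reflexive, which has finite global dimension and is a maximal Cohen–Macaulay $R$-module [V2].

Let $P\subset\mathbb R^d$ be a $d$-dimensional rational polytope, and let $\mathbb L\subset\mathbb Q^d$ be a lattice containing its vertices. Let $M$ be the group of affine functions that are integral on $\mathbb L$. Put
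$$R(P,\mathbb L)=\Bbbk[\chi^m : m\in M,\ m\ge 0\text{ on }P],\qquad R_P=R(P,\mathbb Z^d).$$
Up to torus factors, these are the coordinate rings of all affine Gorenstein toric varieties. Van den Bergh conjectured that they all have NCCRs [V3, Conjecture 3.7].

**Previous results.** The conjecture is known in the following cases:

- simplices, by the skew group ring;
- polygons, by Broomhead [Br];
- quotients of quasi-symmetric representations, by Špenko and Van den Bergh [SV1];
- polytopes with $d+2$ vertices [V2, To, MS];
- some special families, most recently those that Hanihara and Nakajima obtain from total spaces of vector bundles (see [HN] and its references).

These constructions use sums of rank one modules. Such sums do not suffice in general, already for $d=3$ [SV1, Example 10.1], although that example has an NCCR of another kind [SV2]. For arbitrary polytopes, the known non-commutative resolutions are not crepant [SV1, FMS].

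**New results.** Our main theorem has no restriction on the dimension, the shape or the class group.

**Theorem A.** *For every rational polytope $P$ there is a finite set $A\subset P\cap\mathbb Q^d$, containing the vertices, such that $R=R(P,\mathbb L)$ has an NCCR $\operatorname{End}_R(N)$ for every lattice $\mathbb L\supset A$. In particular, there is $c\ge1$ such that $R_{kP}$ has an NCCR for all positive multiples $k$ of $c$.*

*The module $N$ is $M$-graded and Cohen–Macaulay, and has $R$ as a summand. The NCCR is derived equivalent to the crepant stacky resolution given by any regular lattice triangulation of $P$.*

For a lattice polytope $P$ we have
$$R_{kP}\cong R(P,\tfrac1k\mathbb Z^d)=(R_P)^{\mu_k^d}.$$
Thus *every affine Gorenstein toric variety has a Gorenstein quotient, by a finite subgroup of its torus, which has an NCCR*. This is the non-commutative counterpart of the theorem of Knudsen, Mumford and Waterman that some $\operatorname{Spec}R_{kP}$ has a projective crepant resolution [KKMS]. For sufficiently divisible $k$, Theorem A gives a tilting complex on that resolution.

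A lattice polytope is *alcoved* if it is defined by inequalities $x_a-x_b\le c_{ab}$, where $c_{ab}\in\mathbb Z$, $0\le a,b\le d$ and $x_0=0$.

**Theorem B.** *Van den Bergh's conjecture holds for all alcoved polytopes. All conclusions of Theorem A hold for them with $\mathbb L=\mathbb Z^d$.*

This covers cubes, products of simplices and hypersimplices. For example, the singularities $u_1\cdots u_m=v_1\cdots v_n$ and $u_1v_1=\dots=u_dv_d$ have NCCRs.

Stafford and Van den Bergh showed that centres of homologically homogeneous algebras have rational singularities [StV]. Ingalls and Yasuda ask which rings occur as such centres [InY]. All toric rings do, whether Gorenstein or not.

**Theorem C.** *Let $S$ be the coordinate ring of any normal affine toric variety. There is an $S$-order in a matrix algebra over $\operatorname{Frac}S$ which is maximal Cohen–Macaulay and has global dimension $\dim S$.*

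We do not prove that one can take $c=1$ for every lattice polytope, so the full conjecture remains open.

**Method.** On a crepant resolution, a generator without positive self-extensions is automatically tilting. Such generators can be glued along filtrations (§3).

To find a filtration, we project $P$ to a polytope of one dimension less and cut $P$ successively by hyperplanes. The pullback from the base gives the first subquotient. Each cut gives a further subquotient, and after dividing by it the two sides of the cut become independent.

These subquotients are module categories over algebras on the base. The key point (§6) is that the algebras are built from nef line bundles, which allows induction on the dimension. Dilation is used only to make the vertices created by cutting and projecting integral.

The use of $\mathcal O,\mathcal O(1)$ for a cut is inspired by [V1], and the use of gluing by [HP].

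## 2. Toric stacks

Let $A\subset P\cap\mathbb L$ be finite, and let $\Gamma$ be a triangulation of $P$ with vertices in $A$. Let $U_\Gamma\subset\mathbb A^A$ be the set of points whose vanishing coordinates index a simplex of $\Gamma$ (possibly empty). Let $G_A$ be the diagonalizable group with character group $\mathbb Z^A/M$. Then
$$\mathcal X_\Gamma=[U_\Gamma/G_A]$$
is a smooth toric Deligne–Mumford stack, independent of $A$ [BCS]. It is proper over $\operatorname{Spec}R(P,\mathbb L)$ and has trivial canonical bundle. A subcomplex $K$ defines an open substack $\mathcal X_K$. We identify subcomplexes with their supports.

Let $T=\operatorname{Spec}\Bbbk[M]$. Write $D(K)$ for the unbounded derived $\infty$-category of $T$-equivariant quasi-coherent sheaves on $\mathcal X_K$. All functors are derived. The *twists* $X(m)$ of an object are its tensor products with the characters $m\in M$.

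A function $\phi\in\mathbb Z^A$ gives an equivariant line bundle $\mathcal O(\phi)=\mathcal O(-\sum\phi(v)D_v)$. These line bundles are compact generators of $D(K)$, since $U_\Gamma$ is quasi-affine. Extend $\phi$ from the vertices affinely over each simplex. The usual Čech computation [CLS, Theorem 9.1.3] gives
$$H^i(\mathcal X_K,\mathcal O(\phi))_m=\widetilde H^{i-1}\big(\{x\in K: m(x)<\phi(x)\}\big).\tag{1}$$

A function $\omega:A\to\mathbb R$ defines a *regular subdivision* of $A$. Its cells are the sets $\{a\in A:\ell(a)=\omega(a)\}$, for affine functions $\ell\le\omega$. We use the following facts [GKZ, Chapter 7].

- The regular subdivisions, ordered by refinement, form the face poset of a polytope. Its vertices are the regular triangulations, and its edges are called *flips*. Hence two regular triangulations refining a given regular subdivision are joined by flips refining it.
- For a flip $S$, the affine relations supported in cells of $S$ span a line $\mathbb Q\gamma\subset\mathbb Q^A$. Put $A_\pm=\{a:\pm\gamma_a>0\}$. The two endpoints $\Gamma_\pm$ of $S$ consist of the subsets of cells of $S$ that do not contain $A_\pm$.

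We normalize $\gamma$ so that its positive entries sum to $1$. Its negative entries then sum to $-1$. Either sign of $\gamma$ is allowed.

The next lemma is the standard window equivalence [Ka, HL, BFK, CIJS].

**Lemma 2.1.** *The bundles $\mathcal O(\phi)$ with $0\le\langle\gamma,\phi\rangle<1$ generate $D(\Gamma_\pm)$. There is an equivalence $D(\Gamma_+)\simeq D(\Gamma_-)$ sending $\mathcal O(\phi)$ to $\mathcal O(\phi)$ for all these $\phi$. It commutes with twists, and with tensoring by $\mathcal O(\psi)$ whenever $\langle\gamma,\psi\rangle=0$.*

*Proof.* The Koszul complex on the coordinates in $A_\pm$ is exact on $U_{\Gamma_\pm}$. Applying it repeatedly moves $\langle\gamma,\phi\rangle$ into $[0,1)$. This proves generation.

Let $U_S$ be the union of the affine opens $U_C=\{x_a\neq0\text{ for }a\notin C\}$, where $C$ runs over the cells of $S$. This cover is closed under intersection. The complement of $U_{\Gamma_+}$ in $U_S$ is $\{x_a=0: a\in A_+\}$. It meets $U_C$ only if $A_+\subset C$. In that case $A_-\subset C$ too, because $\langle\gamma,\omega-\ell\rangle=0$.

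The local cohomology of $\mathcal O(U_C)$ along this locus is therefore spanned by monomials $x^\alpha$ with $\alpha\le-1$ on $A_+$ and $\alpha\ge0$ on $A_-$. They satisfy $\langle\gamma,\alpha\rangle\le-1$, so they do not contribute to the cohomology of $\mathcal O(\phi)$ when $|\langle\gamma,\phi\rangle|<1$. The same holds for $\Gamma_-$. Thus the subcategory generated by our bundles on $[U_S/G_A]$ restricts equivalently to both sides. ∎

The same proof works without equivariance, or for a larger torus acting through $T$.

## 3. From filtrations to NCCRs

Below, a *category* is a compactly generated stable $\infty$-category tensored over $D(BT)$, so that twists are defined. Write $\langle E\rangle$ for the localizing subcategory generated by the twists of $E$.

A compact object $E$ is *presilting* if $\operatorname{Hom}(E,E(m)[i])=0$ for all $m\in M$ and $i>0$. A category $\mathcal C$ is *stratified, starting with $E_1$*, if there is a finite sequence
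$$\mathcal C_0=\mathcal C,\qquad \mathcal C_i=\mathcal C_{i-1}/\langle E_i\rangle,\qquad \mathcal C_n=0,$$
with $E_i$ presilting in $\mathcal C_{i-1}$.

**Lemma 3.1.**

1. *Let $\mathcal W\subset\mathcal C$ be generated by compact objects of $\mathcal C$ and be stable under twists. If $\mathcal W$ and $\mathcal C/\mathcal W$ are stratified, then so is $\mathcal C$, with the same starting object as $\mathcal W$.*
2. *If $E=E'\oplus E''$ is presilting and $\mathcal C=\langle E\rangle$, then $\mathcal C/\langle E'\rangle$ is stratified.*

*Proof.* For (1), concatenate the two sequences.

For (2), consider the objects $X$ with $\operatorname{Hom}(E(m),X[i])=0$ for all $m$ and all $i>0$. They are closed under colimits. Start with $E''$, repeatedly cone off all maps from the objects $E'(m)[i]$ with $i\ge0$, and take the colimit. The result lies in this class, and it is the projection of $E''$ to $\langle E'\rangle^\perp$. So $E''$ is a presilting generator of the quotient. ∎

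**Proposition 3.2.** *Let $\Gamma$ be a lattice triangulation of $P$, and suppose that $D(\Gamma)$ is stratified, starting with $\mathcal O$. Then $R=R(P,\mathbb L)$ has an NCCR $\operatorname{End}_R(N)$ derived equivalent to $\mathcal X_\Gamma$. Here $N$ is $M$-graded and Cohen–Macaulay, and has $R$ as a summand.*

*Proof.* Put $\mathcal X=\mathcal X_\Gamma$, and let $\mathcal T$ be the triangulated category of compact objects of $D(\Gamma)$. By properness, $\bigoplus_{m,i}\operatorname{Hom}(X,Y(m)[i])$ is a finitely generated $R$-module for $X,Y\in\mathcal T$. In particular $\mathcal T$ is Hom-finite and Krull–Schmidt.

*Gluing.* Let $E\in\mathcal T$ be presilting, and put $\mathcal P=\operatorname{add}\{E(m):m\in M\}$. By the finiteness above, $\mathcal P$ is functorially finite, and for each $X\in\mathcal T$ we have $\operatorname{Hom}(X,\mathcal P[i])=0=\operatorname{Hom}(\mathcal P,X[i])$ for $i\gg0$. Under these conditions Iyama and Yang [IY, Theorems 3.1 and 3.7] prove the following.

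- There is an equivalence $\mathcal Z/[\mathcal P]\simeq\mathcal T/\operatorname{thick}\mathcal P$, where $\mathcal Z$ consists of the objects having no positive extensions to or from $\mathcal P$.
- Presilting subcategories of the quotient correspond to presilting subcategories of $\mathcal T$ containing $\mathcal P$.

By the first statement the quotient is Krull–Schmidt, hence idempotent complete. By [Ne] it is therefore the category of all compact objects of $D(\Gamma)/\langle E\rangle$. By the second statement, a presilting object of it lifts to an object $E'\in\mathcal Z$ with $E\oplus E'$ presilting.

Iterating along the stratification gives a presilting generator $E$ having $\mathcal O$ as a summand. After forgetting equivariance, $E$ generates $D^b(\operatorname{coh}\mathcal X)$, and $\Lambda=\operatorname{RHom}_{\mathcal X}(E,E)$ lies in $D^{\le0}(R)$.

*Tilting.* The canonical sheaves of $\mathcal X$ and $R$ are trivial. Grothendieck duality therefore gives
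$$\Lambda\cong\operatorname{RHom}_R(\Lambda,R)\in D^{\ge0}(R).$$
So $\Lambda$ is concentrated in degree zero and is maximal Cohen–Macaulay. (Compare the case of symmetric algebras in [AI].)

Since $\mathcal X$ is smooth and separated, the structure sheaf of its diagonal is perfect. It corresponds to the bimodule $\Lambda$ under the equivalence given by $E\boxtimes E^\vee$. Hence $\Lambda$ has finite global dimension, and $D^b(\operatorname{coh}\mathcal X)\simeq D^b(\operatorname{mod}\Lambda)$.

*The module* (compare [IW]). The map $\mathcal X\to\operatorname{Spec}R$ is an isomorphism over the union $U$ of the torus orbits of codimension at most one. Over a local ring, a minimal perfect complex of length $l$ has a nonzero self-extension of degree $l$. As $\mathcal O$ is a summand of $E$, it follows that $E|_U$ is a vector bundle.

Put $N=\Gamma(U,E)$. This is a graded reflexive module with summand $R$. Both $\Lambda$ and $\operatorname{End}_R(N)$ are reflexive and they agree on $U$, so they are equal. Finally, $N$ is an $R$-module summand of $\Lambda$, so it is Cohen–Macaulay. ∎

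## 4. Towers

Consider rational linear surjections
$$\mathbb R^d\xrightarrow{\pi}\mathbb R^{d-1}\xrightarrow{\pi}\cdots\xrightarrow{\pi}\mathbb R^0,$$
and let $P_j$ and $\mathbb L_j$ be the images of $P$ and $\mathbb L$. A hyperplane, facet or edge in $\mathbb R^j$ is *vertical* if it is parallel to $\ker\pi$.

Let $\mathcal H$ be a finite set of rational hyperplanes in $\mathbb R^j$ containing the facet hyperplanes of $P_j$. It subdivides $P_j$ into closed *cells*. The $j$-dimensional cells are *chambers*. An *$\mathcal H$-region* is a nonempty convex union of chambers.

A *dissection* of a polytope is made by cutting it with a hyperplane through its interior, then cutting the pieces independently of each other, and so on finitely many times (possibly zero). The polytopes that occur are its *nodes*, and the uncut ones are its *leaves*.

**Definition 4.1.** A *tower* for $(P,\mathbb L)$ consists of surjections as above, arrangements $\mathcal H_j\subset\mathcal H_j^+$ as above, and regular triangulations $\Delta_j$ of $P_j$. Each $\Delta_j$ has vertices in $\mathbb L_j$ and refines the cells of $\mathcal H_j^+$. For $j\ge1$ we require:

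**(T1)** The map $\pi$ sends each cell of $\mathcal H_j^+$ onto a union of cells of $\mathcal H_{j-1}$, and each simplex of $\Delta_j$ onto a simplex of $\Delta_{j-1}$.

**(T2)** Every $\mathcal H_j$-region has a dissection by non-vertical hyperplanes of $\mathcal H_j^+$ in which each leaf is either

- (a) a simplex without vertical facets, contained in a chamber of $\mathcal H_j$, or
- (b) thin.

Here a subcomplex $K\subset\Delta_j$ is *thin* if its vertical edges have lattice length one, and $K\cap\pi^{-1}(\bar s)$ is empty or a single simplex of $\Delta_j$ for every simplex $\bar s$ of $\Delta_{j-1}$.

**Proposition 4.2.** *For every rational polytope $P$ there is a finite set $A\subset P\cap\mathbb Q^d$ such that $(P,\mathbb L)$ has a tower whenever $\mathbb L\supset A$.*

*Proof.* We first choose the arrangements and projections by descending induction. Let $\mathcal H_d$ consist of the facet hyperplanes of $P$. Given $P_j$ and $\mathcal H_j$, choose a rational simplex $\Theta\supset P_j$.

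We claim that $\Theta$ has a rational dissection into simplices whose interiors meet no hyperplane of $\mathcal H_j$. Treat the hyperplanes $\{h=0\}$ one at a time. Suppose that a simplex has vertices $v,w$ with $h(v)>0>h(w)$. Cut it along the hyperplane through its other vertices and the zero of $h$ on $[v,w]$. Both pieces are simplices with fewer vertices outside $\{h=0\}$, so the process ends.

Let $\mathcal H_j^+$ consist of $\mathcal H_j$ and all the cutting hyperplanes. Choose a rational $\pi$ such that no hyperplane of $\mathcal H_j^+$ and no facet of a leaf is vertical. Intersect the dissection with an $\mathcal H_j$-region and discard the cuts that divide nothing. This gives (T2), with all leaves of type (a). Now choose $\mathcal H_{j-1}$ large enough that the projection of each cell of $\mathcal H_j^+$ is a union of cells.

Next we construct the triangulations by ascending induction. The polytopes $F\cap\pi^{-1}(\bar s)$, with $F$ a cell of $\mathcal H_j^+$ and $\bar s\in\Delta_{j-1}$, subdivide $P_j$. This subdivision is regular, being the common refinement of two regular subdivisions.

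Its vertices project to vertices. Indeed, write a vertex as $\{v\}=F\cap\pi^{-1}(\bar s)$, with $\pi(v)$ in the relative interior of $\bar s$. Since $\pi(F)$ is a subcomplex of $\Delta_{j-1}$, it contains $\bar s$. Hence $\bar s=\{\pi(v)\}$.

Let $\Delta_j$ be a regular triangulation refining this subdivision without new vertices. Then (T1) holds. Finally, let $A$ be the vertex set of $\Delta_d$. Its image in $\mathbb R^j$ is the vertex set of $\Delta_j$. ∎

**Proposition 4.3.** *If $P$ is alcoved, then $(P,\mathbb Z^d)$ has a tower.*

*Proof.* The hyperplanes $x_a-x_b\in\mathbb Z$, for $0\le a<b\le j$, triangulate $\mathbb R^j$. The maximal simplices, called alcoves, have vertices
$$v,\quad v+e_{w(1)},\quad\dots,\quad v+e_{w(1)}+\dots+e_{w(j)},$$
where $v\in\mathbb Z^j$ and $w$ is a permutation. Let $\pi$ forget the last coordinate. It maps alcoves simplicially onto alcoves, so each $P_j$ is a convex union of alcoves.

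Let $\mathcal H_j=\mathcal H_j^+$ consist of the above hyperplanes that meet $P_j$, and let $\Delta_j$ be the triangulation they define. It is regular, and (T1) holds.

Dissect a region by all the hyperplanes $x_j-x_a\in\mathbb Z$ with $a<j$. Let $\lambda$ be a leaf and $\bar s\in\Delta_{j-1}$. The convex subcomplex $\lambda\cap\pi^{-1}(\bar s)$ lies weakly on one side of every hyperplane of the arrangement, so it is empty or a single simplex. Vertical edges have length one. So every leaf is thin. ∎

From now on we fix a tower. Let $M_j\subset M$ be the group of affine functions integral on $\mathbb L_j$. The torus $T$ acts on each $\mathcal X_{\Delta_j}$ through a quotient, and all categories remain equivariant for the full torus $T$.

By (T1), $\pi$ induces morphisms $\pi:\mathcal X_{\Delta_j}\to\mathcal X_{\Delta_{j-1}}$ with $\pi^*\mathcal O(\psi)=\mathcal O(\psi\circ\pi)$. We write $\bar K=\pi(K)$. At level $j$ we choose $z$ with $M_j=M_{j-1}\oplus\mathbb Zz$.

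## 5. The leaves

**Lemma 5.1.** *If $K$ is thin, then $\pi_*:D(K)\to D(\bar K)$ kills no nonzero object.*

*Proof.* The claim is local on the base, so we may assume that $K$ is a simplex. It has at most one vertical edge, and that edge has length one. So every integer function on its vertices has the form $\psi\circ\pi+az$, with $a\in\mathbb Z$ and $\psi$ an integer function on the vertices of $\bar K$. Hence the twists of the bundles $\pi^*\mathcal O(\psi)$ generate $D(K)$. ∎

For leaves of type (a) we need a McKay correspondence that is compatible with the projection.

**Proposition 5.2.** *Let $\lambda$ be a leaf of type (a), and let $A$ be the set of vertices of $\Delta_j$ in $\lambda$. There is a presilting generator $E=E'\oplus E''$ of $D(\lambda)$ such that:*

1. *$\langle E'\rangle$ is the subcategory generated by $\pi^*D(\bar\lambda)$;*
2. *if $\phi$ is affine on $\lambda$ and integral on $A$, then $E\otimes\mathcal O(\phi)$ is a sum of twists of summands of $E$.*

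*Proof.* Let $\Gamma_{\rm triv}$ be the triangulation of $\lambda$ with one maximal simplex. Its stack is the quotient of an affine space by a finite abelian group. The sum of its line bundles, taken up to twist, is a presilting generator satisfying (2).

It therefore suffices to join $\Delta_j|_\lambda$ to $\Gamma_{\rm triv}$ by flips such that the equivalences of Lemma 2.1 carry the subcategory in (1) to one generated by line bundles.

*Step 1: a minimal model of the projection.* As $\lambda$ has no vertical facet, the projections of its vertices satisfy a unique affine relation up to scale, and all its coefficients are nonzero. So the vertices split as $C_+\sqcup C_-$, and there are convex combinations
$$o_\pm=\sum_{v\in C_\pm}\alpha_vv,\qquad\alpha_v>0,\qquad\pi(o_+)=\pi(o_-)=:\bar o .$$

Let $\Gamma_{\min}$ be obtained from $\Gamma_{\rm triv}$ by stellar subdivision at $o_+$ and $o_-$. Its maximal simplices are
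$$s(v_+,v_-)=\operatorname{conv}\big(o_+,\,o_-,\,C_+\setminus v_+,\,C_-\setminus v_-\big),\qquad v_\pm\in C_\pm .$$
Each is a union of fibres of $\pi|_\lambda$, since along a fibre only the coefficients of $o_+$ and $o_-$ change. Their images form a triangulation $\bar\Gamma_{\min}$ of $\bar\lambda$.

The image of $s(v_+,v_-)$ is the intersection of the projections of the facets of $\lambda$ opposite $v_+$ and $v_-$. So $\bar\Gamma_{\min}$ is the common refinement of the projections of the top and the bottom of $\lambda$. It is therefore regular, and by (T1) it is refined by $\Delta_{j-1}|_{\bar\lambda}$. In particular $\bar o\in\bar A$. The fibre $[o_-,o_+]$ is then a subcomplex, so $o_\pm\in A$.

*Step 2: reduction to the minimal model.* Let $\bar S$ be a regular subdivision of $\bar A$, given by $\bar\omega$, whose cells lie in simplices of $\bar\Gamma_{\min}$. Let $\pi^*\bar S$ be the regular subdivision of $A$ given by $\bar\omega\circ\pi$.

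Its maximal cells are the sets $A\cap\pi^{-1}(\bar C)$, for the maximal cells $\bar C$ of $\bar S$. Indeed, these sets are cells. The top and bottom of $\lambda$ are affine over $\operatorname{conv}\bar C$, and $A$ contains the endpoints of the fibres over $\bar A$. So the convex hulls of these sets cover $\lambda$.

If $\bar\Gamma$ is such a regular triangulation, we say that a regular triangulation $\Gamma$ *lies over* $\bar\Gamma$ if it refines $\pi^*\bar\Gamma$. Then $\pi$ induces $\mathcal X_\Gamma\to\mathcal X_{\bar\Gamma}$. Let $\mathcal W(\Gamma)\subset D(\Gamma)$ be the subcategory generated by pullbacks.

Join $\Delta_{j-1}|_{\bar\lambda}$ to $\bar\Gamma_{\min}$ by flips whose cells lie in simplices of $\bar\Gamma_{\min}$. Let $\bar S$ be one of these flips, with normalized relation $\beta$ and endpoints $\bar\Gamma,\bar\Gamma'$. Let $\Gamma,\Gamma'$ be any regular triangulations lying over $\bar\Gamma,\bar\Gamma'$. By Lemma 2.1, both $\mathcal W(\Gamma)$ and $\mathcal W(\Gamma')$ are generated by the twists of
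$$\mathcal O(\psi\circ\pi),\qquad\psi\in\mathbb Z^{\bar A},\quad0\le\langle\beta,\psi\rangle<1.\tag{2}$$

Join $\Gamma$ to $\Gamma'$ by flips refining $\pi^*\bar S$, and let $\gamma$ be the normalized relation of one of them. Summing $\gamma$ over the fibres of $A\to\bar A$ gives an affine relation supported in a cell of $\bar S$. This relation equals $t\beta$ for some $t$. Comparing $\ell^1$-norms gives $|t|\le1$, and we choose the sign of $\gamma$ so that $t\ge0$. For $\psi$ as in (2),
$$\langle\gamma,\psi\circ\pi\rangle=t\langle\beta,\psi\rangle\in[0,1).$$
So each of these flips preserves the bundles (2), and their composite takes $\mathcal W(\Gamma)$ to $\mathcal W(\Gamma')$.

The same argument, with $\beta=0$, compares two triangulations lying over the same $\bar\Gamma$. Altogether we can carry $\mathcal W(\Delta_j|_\lambda)$ to $\mathcal W(\Gamma_{\min})$.

*Step 3: removing $o_\pm$.* The two stellar subdivisions are flips, with relations
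$$\gamma_\pm=e_{o_\pm}-\sum_{v\in C_\pm}\alpha_ve_v.$$
If $C_\pm$ is a single point, then $\gamma_\pm=0$ and that flip is omitted. Otherwise $\pi(C_\pm)$ is not a simplex of $\bar\Gamma_{\min}$. Its Koszul complex lets us move $\langle\gamma_\pm,\psi\circ\pi\rangle$ into $[0,1)$ without changing $\langle\gamma_\mp,\psi\circ\pi\rangle$.

So $\mathcal W(\Gamma_{\min})$ is generated by line bundles satisfying the conditions of Lemma 2.1 for both flips. These are carried to line bundles on $\mathcal X_{\Gamma_{\rm triv}}$. ∎

## 6. The induction

Let $\mathcal H$ be $\mathcal H_j$ or $\mathcal H_j^+$, and let $\tau$ be an $\mathcal H$-region. Consider the functions $\phi$ on $\tau$ that are **concave**, affine on each cell of $\mathcal H$, and integral at the vertices of $\Delta_j$. Let
$$\mathcal N(\tau,\mathcal H)\subset D(\tau)$$
be the smallest full subcategory that contains these nef bundles $\mathcal O(\phi)$ and is closed under twists, colimits and extensions. It is closed under $[1]$ and under tensor products.

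**Lemma 6.1.** *For an $\mathcal H_j^+$-region $\tau$, we have $\pi_*\mathcal N(\tau,\mathcal H_j^+)\subset\mathcal N(\bar\tau,\mathcal H_{j-1})$.*

*Proof.* Since $\pi_*$ preserves colimits, it suffices to treat a generator $\mathcal O(\phi)$. For $a\in\mathbb Z$ and $y\in\bar\tau$ put
$$\phi_a(y)=\max\{\phi(x)-az(x):x\in\tau,\ \pi(x)=y\}.$$
This function is continuous and concave, because $\tau$ is a convex polytope and $\phi$ is concave and piecewise affine.

On each fibre the maximum is attained on a cell of $\mathcal H_j^+$ on which $\pi$ is injective. By (T1), on the interior of a chamber of $\mathcal H_{j-1}$ the function $\phi_a$ is thus the maximum of a fixed finite set of affine functions. There it is both convex and concave, hence affine. It is integral at vertices, since the fibre over a vertex is a subcomplex.

Let $\bar s\subset\bar\tau$ be a simplex and $\psi$ an integer function on its vertices. Apply (1) to the concave function $\phi+\psi\circ\pi$ on the convex set $\tau\cap\pi^{-1}(\bar s)$. There is no higher cohomology. For $\bar m\in M_{j-1}$, the monomial $\chi^{\bar m+az}$ is a section exactly when $\bar m\ge\phi_a+\psi$ on $\bar s$. Hence, up to twists of the summands,
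$$\pi_*\mathcal O(\phi)=\bigoplus_{a\in\mathbb Z}\mathcal O(\phi_a).\qquad∎$$

We recall a standard form of Morita theory [Lu, §4.8.5]. Let $\mathcal C$ be tensored over $D(K)$ and let $E\in\mathcal C$ be compact. Since $D(K)$ is generated by compact invertible objects, the functor $-\otimes E$ has a $D(K)$-linear, colimit-preserving right adjoint $G$. The object $\mathcal S=G(E)$ is an associative algebra in $D(K)$. The subcategory generated by $D(K)\otimes E$ is equivalent to $\operatorname{Mod}\mathcal S$, and the projection onto it is
$$X\longmapsto G(X)\otimes_{\mathcal S}E.\tag{3}$$

**Theorem 6.2.** *Let $Q$ be an $\mathcal H_j$-region. Let $\mathcal R$ be an associative algebra in $D(Q)$ whose underlying object lies in $\mathcal N(Q,\mathcal H_j)$. Then $\operatorname{Mod}\mathcal R$ is stratified, starting with $\mathcal R$.*

*Proof.* We use induction on $j$. For $j=0$ the stack is $\mathbb A^1$ and $\mathcal R$ has no positive cohomology. So $\mathcal R$ is a presilting generator.

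Let $j\ge1$, and fix a dissection of $Q$ as in (T2). For a node $\tau$, put $\mathcal C_\tau=\operatorname{Mod}(\mathcal R|_\tau)$. This category is tensored over $D(\bar\tau)$ through $\pi^*$. Let $\mathcal W_\tau$ be the subcategory generated by $D(\bar\tau)\otimes\mathcal R|_\tau$, and put
$$\mathcal G_\tau=\mathcal C_\tau/\mathcal W_\tau\simeq\mathcal W_\tau^\perp=\{X\in\mathcal C_\tau:\pi_*X=0\}.$$

We have $\mathcal W_Q\simeq\operatorname{Mod}(\pi_*\mathcal R)$. By Lemma 6.1 and induction, $\mathcal W_Q$ is stratified, starting with $\mathcal R$. By Lemma 3.1(1), it remains to show that $\mathcal G_Q$ is stratified. We prove this for every $\mathcal G_\tau$, working from the leaves to the root.

*Step 1: leaves.* If $\tau$ is thin, then $\mathcal G_\tau=0$ by Lemma 5.1.

If $\tau$ has type (a), take $E=E'\oplus E''$ from Proposition 5.2. As $\tau$ lies in a chamber of $\mathcal H_j$, the object $\mathcal R|_\tau$ is built by twists, colimits and extensions from bundles $\mathcal O(\phi)$ with $\phi$ affine. Proposition 5.2(2) then gives
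$$\operatorname{Hom}(E,\mathcal R\otimes E(m)[i])=0\qquad(m\in M,\ i>0).$$
So $\mathcal R\otimes E$ is a presilting generator of $\mathcal C_\tau$. Its summand $\mathcal R\otimes E'$ generates $\mathcal W_\tau$. By Lemma 3.1(2), $\mathcal G_\tau$ is stratified.

*Step 2: the subcategory attached to a cut.* Suppose that $\tau$ is cut by the non-vertical hyperplane $\{h=0\}$, where $h\in M_j$. Put
$$\tau_\pm=\tau\cap\{\pm h\ge0\},\qquad\tau_0=\tau_+\cap\tau_-,\qquad H=\mathcal O(\min(0,h)).$$
From now on we work on $\mathcal X_\tau$ and suppress twists. The sections $1$ and $\chi^h$ of $H$ have non-vanishing loci $\mathcal X_{\tau_+}$ and $\mathcal X_{\tau_-}$, which cover $\mathcal X_\tau$. This gives an exact sequence
$$0\to H^{-1}\to\mathcal O^{\oplus2}\to H\to0.\tag{4}$$
The function $\min(0,h)$ is concave, so $H$ lies in $\mathcal N(\tau,\mathcal H_j^+)$. By (4), so does $H^{-1}[1]$. Write $\bar{\mathcal N}=\mathcal N(\bar\tau,\mathcal H_{j-1})$. Lemma 6.1 gives
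$$\pi_*\mathcal R\in\bar{\mathcal N},\qquad\pi_*(H\otimes\mathcal R)\in\bar{\mathcal N},\qquad\pi_*(H^{-1}\otimes\mathcal R)[1]\in\bar{\mathcal N}.\tag{5}$$

Let $F$ be the image of $H\otimes\mathcal R$ in $\mathcal G_\tau$. It is compact there. Let $\mathcal V\subset\mathcal G_\tau$ be the subcategory generated by $D(\bar\tau)\otimes F$. By (3), as an object of $\mathcal W_\tau^\perp$,
$$F=\operatorname{cone}\big(\pi_*(H\otimes\mathcal R)\otimes_{\pi_*\mathcal R}\mathcal R\to H\otimes\mathcal R\big).$$
On $\mathcal W_\tau^\perp$, the right adjoint of $-\otimes F$ is $\pi_*(H^{-1}\otimes-)$. So $\mathcal V\simeq\operatorname{Mod}\mathcal R'$, where the algebra $\mathcal R'=\pi_*(H^{-1}\otimes F)$ lies in a triangle
$$B\to\pi_*\mathcal R\to\mathcal R'\to B[1],\qquad B=\pi_*(H\otimes\mathcal R)\otimes_{\pi_*\mathcal R}\pi_*(H^{-1}\otimes\mathcal R).$$
The object $B[1]$ is the colimit of the bar construction, whose terms are
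$$\pi_*(H\otimes\mathcal R)\otimes(\pi_*\mathcal R)^{\otimes n}\otimes\pi_*(H^{-1}\otimes\mathcal R)[1].$$
By (5), all these terms lie in $\bar{\mathcal N}$. Hence $B[1]\in\bar{\mathcal N}$, and so $\mathcal R'\in\bar{\mathcal N}$. Since $\bar\tau$ is an $\mathcal H_{j-1}$-region, the induction on $j$ shows that $\mathcal V$ is stratified.

*Step 3: the two sides become independent.* We claim that restriction gives an equivalence
$$\mathcal G_\tau/\mathcal V\simeq\mathcal G_{\tau_+}\times\mathcal G_{\tau_-}.\tag{6}$$
The left side is the category of $X\in\mathcal C_\tau$ with $\pi_*X=0=\pi_*(H^{-1}\otimes X)$. By (4), this is equivalent to $\pi_*(H^n\otimes X)=0$ for all $n\in\mathbb Z$. Inverting either section of $H$, we get for such $X$
$$\pi_*(X|_{\tau_\pm})=\operatorname{colim}_n\pi_*(H^n\otimes X)=0.$$
Thus $X|_{\tau_\pm}\in\mathcal G_{\tau_\pm}$.

Conversely, let $X_\pm\in\mathcal G_{\tau_\pm}$. The open substack $\mathcal X_{\tau_0}\subset\mathcal X_{\tau_\pm}$ is obtained by inverting the function $\chi^{\pm h}$. Hence $\pi_*(X_\pm|_{\tau_0})=0$.

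The subcomplex $\tau_0$ is thin. Indeed, $\pi$ is injective on it, so $\tau_0\cap\pi^{-1}(\bar s)$ is identified with a convex subcomplex of $\bar s$, which is a face. Lemma 5.1 now gives $X_\pm|_{\tau_0}=0$.

By Zariski descent, the pairs $(X_+,X_-)$ vanishing on $\mathcal X_{\tau_0}$ form a full subcategory of $\mathcal C_\tau$. Let $X$ be the object corresponding to our pair. As $H$ is trivial on each $\mathcal X_{\tau_\pm}$, Mayer–Vietoris gives
$$\pi_*(H^n\otimes X)=\pi_*X_+\oplus\pi_*X_-=0.$$
This proves (6).

The categories $\mathcal G_{\tau_\pm}$ are stratified by induction along the dissection, and $\mathcal V$ is stratified by Step 2. Lemma 3.1(1) shows that $\mathcal G_\tau$ is stratified. ∎

## 7. Proofs of the main theorems

**Proof of Theorems A and B.** Proposition 4.2, respectively Proposition 4.3, provides a tower. Theorem 6.2 with $Q=P$ and $\mathcal R=\mathcal O$ shows that $D(\Delta_d)$ is stratified, starting with $\mathcal O$. Proposition 3.2 gives the NCCR and its derived equivalence with $\mathcal X_{\Delta_d}$.

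Any two regular lattice triangulations of $P$ are joined by flips, so their stacks are derived equivalent by Lemma 2.1. For the statement on dilates, choose $c$ with $A\subset\frac1c\mathbb Z^d$. ∎

**Proof of Theorem C.** We may remove torus factors and assume $S\ne\Bbbk$. Slice the cone of $S$ by a primitive character in the interior of its dual cone. This gives a rational polytope $Q\subset\mathbb R^d$ with
$$S=\Bbbk[\chi^m:m\in M,\ m\ge0\text{ on }Q],$$
where $M$ is the group of affine functions integral on $\mathbb Z^d$.

By Theorem A there is $k$ such that
$$R_{kQ}\cong\Bbbk[\chi^m:m\in M+\tfrac1k\mathbb Z,\ m\ge0\text{ on }Q]$$
has an NCCR $\Lambda=\operatorname{End}(N)$ with $N$ torus-equivariant. The subgroup $\mu_k$ of the torus dual to $(M+\frac1k\mathbb Z)/M$ acts faithfully on $R_{kQ}$, with invariant ring $S$.

The algebra $\Lambda\rtimes\mu_k$ is maximal Cohen–Macaulay over $S$. It has the same global dimension as $\Lambda$, namely $d+1=\dim S$ [V2, Lemma 4.2]. Put $K=\operatorname{Frac}S$. Since $\operatorname{Frac}R_{kQ}$ is Galois over $K$ with group $\mu_k$, we have
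$$(\Lambda\rtimes\mu_k)\otimes_SK\cong\operatorname{End}_K(N\otimes_SK).$$
So $\Lambda\rtimes\mu_k$ is the required order. Its centre is $S$, because $S$ is normal. ∎
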